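\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cI}{{\mathcal{I}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\Hi}{{\mathcal{H}^{\infty}}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{\bf Theorem}
\newtheorem{coro}{\bf Corollary}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{lem}{\bf Lemma}

\begin{document}
\title{The closed ideals of the algebra of bounded analytic functions.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all the closed ideals of $\Hi$: they are the limits of the ideals of finite subsets of the disk. We deduce a membership criterion for closures of finitely generated ideals, and we show that a closed ideal is determined by its multiplicities whenever its hull contains no nontrivial Gleason part.
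\end{abstract}

\maketitle

\section{\bf Introduction.}

We write $\Hi$ for the Banach algebra of bounded analytic functions in the unit disk $\D,$ with the supremum norm $\|\cdot\|,$ and $\T$ for the unit circle. By the Beurling--Rudin theorem \cite{Rud}, a closed ideal of the disk algebra is determined by an inner function and a closed subset of $\T.$ Similar descriptions hold in many separable algebras of smooth analytic functions \cite{Bou,Kor,Shi}. In nonseparable algebras the known results are partial. For the big Lipschitz algebras $Lip_\omega$ with $\omega(t^2)\geq c\,\omega(t),$ Bouya and Zarrabi \cite{BZ} proved that a closed ideal contains every function which is divisible by its inner factor, vanishes on its hull, and satisfies the little Lipschitz condition there. This scale of algebras ends, formally for $\omega\equiv1,$ at $\Hi.$ The purpose of this paper is to describe all the closed ideals of $\Hi.$ This is done in Theorem \ref{main1}.

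Let $\cM$ be the maximal ideal space of $\Hi,$ let $\cG\subset\cM$ be the union of the nontrivial Gleason parts \cite{Hof}, and let $E_\cI\subseteq\cM$ be the hull of an ideal $\cI.$ The earlier descriptions concern special hulls or special ideals. Hedenmalm \cite{Hed} studied hulls lying over a single point of $\T,$ and Gorkin, Hedenmalm and Mortini \cite{GHM} studied hulls in the Shilov boundary. Gorkin and Mortini \cite{GM1,GM2} treated prime ideals and hulls made of trivial points, see also \cite{Izu}. Gorkin, Izuchi and Mortini \cite{GIM} settled the case $E_\cI\subset\cG,$ see also \cite{II}. For finitely generated ideals, Bourgain \cite{Bour} proved that $f$ lies in the closure of $(f_1,\dots,f_n)$ if $|f|=o(\sum|f_j|)$ as $\sum|f_j|\to0,$ and that the inequality $|f|\leq\sum|f_j|$ is not enough.

For a finite set $Z\subset\D,$ possibly empty, let $B_Z$ be the Blaschke product with simple zeros at the points of $Z,$ and put
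$$\|f\|_Z:=\dist(f,B_Z\Hi)=\inf\{\|h\|\ :\ h\in\Hi,\ h=f\text{ on }Z\}.$$
This quantity is explicit. By Pick's theorem it is the least $t\geq0$ for which the matrix
$$\Big[\frac{t^2-f(z)\overline{f(w)}}{1-z\overline{w}}\Big]_{z,w\in Z}$$
is positive semidefinite. Our main result is the following.

\begin{thm}\label{main1}
For every ideal $\cI\subseteq\Hi$ there is a net $(Z_\alpha)$ of finite subsets of $\D$ such that
\begin{equation}\label{net}
\dist(f,\cI)=\lim_\alpha\|f\|_{Z_\alpha},\qquad\text{for every }f\in\Hi.
\end{equation}
Consequently the closed ideals of $\Hi$ are exactly the sets $\{f\in\Hi:\lim_\alpha\|f\|_{Z_\alpha}=0\},$ where $(Z_\alpha)$ is a net of finite subsets of $\D.$
\end{thm}

The net is not unique. For maximal ideals the statement is equivalent to Carleson's corona theorem \cite{Car}, that is, to the density of $\D$ in $\cM.$ Thus Theorem \ref{main1} is a corona theorem for all closed ideals. It gives a necessary and sufficient condition in the problem considered by Bourgain.

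\begin{coro}\label{cor1}
For all $f,f_1,\dots,f_n\in\Hi,$
$$\dist\big(f,(f_1,\dots,f_n)\big)=\lim_{\delta\to0}\ \sup\big\{\|f\|_Z\ :\ Z\subset\D\text{ finite},\ \max_j\|f_j\|_Z\leq\delta\big\}.$$
In particular $f$ lies in the closure of $(f_1,\dots,f_n)$ if and only if $\|f\|_{Z_k}\to0$ for every sequence of finite sets such that $\max_j\|f_j\|_{Z_k}\to0.$
\end{coro}

Let $\mu_m$ be the representing measure of $m\in\cM$ on the Shilov boundary. The next corollary says that a closed ideal is determined by its closures in the spaces $L^2(\mu_m).$ For the disk algebra, this assertion is a reformulation of the Beurling--Rudin theorem.

\begin{coro}\label{cor2}
There is an absolute constant $C$ such that, for every ideal $\cI\subseteq\Hi,$
$$\dist(f,\cI)\leq C\sup_{m\in\cM}\ \inf_{g\in\cI}\|f-g\|_{L^2(\mu_m)},\qquad f\in\Hi.$$
\end{coro}

We also obtain pointwise descriptions. Let $\ord(f,m)\in\{0,1,\dots,\infty\}$ be the order of vanishing of $f$ at $m$ along its Gleason part, see section \ref{sect5}. We set
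$$\ord(\cI,m):=\min_{g\in\cI}\ord(g,m),\qquad \Theta_\cI(m):=\sup\{|g(m)|\ :\ g\in\cI,\ \|g\|\leq1\}.$$
Clearly $|f|\leq\|f\|\Theta_\cI$ for every $f\in\cI.$

\begin{thm}\label{main2}
Let $\cI\subseteq\Hi$ be a closed ideal.
\begin{itemize}
\item[$i.$] Let $f\in\Hi.$ If for every $\eps>0$ we have $|f|\leq\eps\,\Theta_\cI$ in some neighborhood of $E_\cI,$ then $f\in\cI.$
\item[$ii.$] If $E_\cI$ contains no nontrivial Gleason part, then
$$\cI=\{f\in\Hi\ :\ \ord(f,m)\geq\ord(\cI,m)\text{ for every }m\in\cM\}.$$
\end{itemize}
\end{thm}

Assertion $i$ is a counterpart in $\Hi$ of the theorem of Bouya and Zarrabi, and it extends Bourgain's theorem to arbitrary ideals. Assertion $ii$ allows the hull to contain both trivial and nontrivial points. It includes the known cases $E_\cI\cap\cG=\emptyset$ and $E_\cI\subset\cG,$ since the closure of every part contains a trivial point \cite{Bud}. Its hypothesis cannot be omitted: if $S$ is a nonconstant singular inner function, then $S\Hi$ and $S^2\Hi$ have the same orders.

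The proof of Theorem \ref{main1} rests on the fact that, although a finitely generated ideal of $\Hi$ need not be principal, it is always approximately principal, with uniform bounds. This is even true for submodules of $L^\infty=L^\infty(\T).$

\begin{thm}\label{main3}
For every $n\geq1$ and $0<\delta<1$ there is a constant $K=K(n,\delta)$ with the following property. If $f_1,\dots,f_n$ lie in the unit ball of $L^\infty,$ then there are $g_j,v_j\in\Hi$ with $\|g_j\|\leq K$ and $\|v_j\|\leq1$ such that the function $q:=g_1f_1+\dots+g_nf_n$ satisfies
$$\|q\|\leq1\qquad\text{and}\qquad\|f_j-qv_j\|\leq\delta,\quad 1\leq j\leq n.$$
One may take $K=C_n\delta^{-C_n},$ where $C_n$ depends only on $n.$
\end{thm}

Two classical theorems are immediate consequences of this statement. If the $f_j$ are analytic and $\max|f_j|\geq2\delta$ in $\D,$ then $|q|\geq\delta$ in $\D,$ which is the corona theorem. If $\mathcal B$ is a closed algebra between $\Hi$ and $L^\infty,$ $f_1=1$ and $f_2\in\mathcal B,$ then $v_1$ is invertible in $\mathcal B$ and $\|f_2-v_2/v_1\|\leq2\delta/(1-\delta).$ Hence $\mathcal B$ is generated by $\Hi$ and conjugates of inner functions, which is the Chang--Marshall solution of the Douglas problem \cite{Cha,Mar}.

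Theorem \ref{main3} also gives a one-to-one classification of the closed ideals which contain an inner function. We call a nonempty family $\cF$ of inner functions a {\it filter} if
\begin{itemize}
\item[$(a)$] for $U_1,U_2\in\cF$ and $\eps>0$ there is $U\in\cF$ with $\dist(U_j,U\Hi)<\eps,$ $j=1,2$;
\item[$(b)$] every inner function $V$ with $\inf_{U\in\cF}\dist(V,U\Hi)=0$ belongs to $\cF.$
\end{itemize}

\begin{coro}\label{cor3}
The map $\cF\mapsto\overline{\bigcup_{U\in\cF}U\Hi}$ is a bijection from the set of filters onto the set of closed ideals of $\Hi$ which contain an inner function.
\end{coro}

In section \ref{sect2} we derive Theorem \ref{main1} and the corollaries from Theorem \ref{main3}. Section \ref{sect3} collects three lemmas based on the $\db$-equation. Section \ref{sect4} contains the proof of Theorem \ref{main3}, whose main step is that an analytic matrix with small determinant is close to one of rank at most one. Theorem \ref{main2} is proved in section \ref{sect5}.

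\section{\bf Proofs of Theorem \ref{main1} and of the corollaries.\label{sect2}}

In this section we assume Theorem \ref{main3}.

\subsection*{\it Proof of Theorem \ref{main1}}
Let $\phi_1,\dots,\phi_n\in\Hi$ have norm at most $1/3,$ let $0<\delta\leq1/3,$ and put $d_j:=\dist(\phi_j,\cI).$ We will find a finite set $Z$ such that
\begin{equation}\label{goal}
\big|\,\|\phi_j\|_Z-d_j\big|\leq3\delta,\qquad 1\leq j\leq n.
\end{equation}
By homogeneity this gives \eqref{net}, the net being indexed by the pairs formed by a finite subset of $\Hi$ and a precision.

Choose $f_j\in\cI$ with $\|\phi_j-f_j\|\leq d_j+\delta,$ so that $\|f_j\|\leq1,$ and let $K:=K(n+1,\delta).$ There is an integer $N$ such that
\begin{equation}\label{montel}
\Big\|\phi_j-h_0z^N-\sum_{i=1}^nh_if_i\Big\|\geq d_j-\delta
\end{equation}
for all $j$ and all $h_0,\dots,h_n\in\Hi$ of norm at most $2K.$ Otherwise, letting $N\to\infty$ and using Montel's theorem, we would obtain an index $j$ and an element of $\cI$ at distance at most $d_j-\delta$ from $\phi_j.$

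We apply Theorem \ref{main3} to $z^N,f_1,\dots,f_n.$ The resulting function $q$ belongs to $\Hi,$ and $|q|\geq1-\delta$ a.e. on $\T$ because $|z^N|=1$ there. So $q=UO,$ with $U$ inner and $O$ outer, $\|1/O\|\leq2.$ Since $\dist(f_j,U\Hi)\leq\delta,$ we have
$$\dist(\phi_j,U\Hi)\leq d_j+2\delta.$$
In computing this distance it is enough to consider the functions $Uk$ with $\|k\|\leq1.$ Such a function $Uk=qk/O$ is a combination of $z^N,f_1,\dots,f_n$ with coefficients of norm at most $2K.$ Hence \eqref{montel} gives
$$\dist(\phi_j,U\Hi)\geq d_j-\delta.$$

If $U$ is constant we take $Z=\emptyset.$ Otherwise, by Frostman's theorem, there are arbitrarily small numbers $a,$ which are not critical values of $U,$ such that $B:=(U-a)/(1-\overline aU)$ is a Blaschke product. Its zeros are simple, and we may assume that $\|B-U\|\leq\delta/2.$ Replacing $U$ by $B$ then changes the above distances by at most $\delta/2.$ Finally, if $Z_k$ consists of the first $k$ zeros of $B,$ then $\|\phi_j\|_{Z_k}$ increases to $\dist(\phi_j,B\Hi),$ again by Montel's theorem. This proves \eqref{goal}.

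Conversely, every net $(Z_\alpha)$ defines a closed ideal, since the $\|\cdot\|_Z$ are submultiplicative seminorms bounded by $\|\cdot\|.$ \qed

\subsection*{\it Proof of Corollary \ref{cor1}}
If $\max_j\|f_j\|_Z\leq\delta,$ then $\|f\|_Z\leq\|f-\sum h_jf_j\|+\delta\sum\|h_j\|$ for all $h_j\in\Hi.$ Thus the limit is at most the distance. The opposite inequality follows from \eqref{net} applied to $f,f_1,\dots,f_n.$ \qed

\subsection*{\it Proof of Corollary \ref{cor2}}
We use the following form of the theorems of Nehari and Fefferman, see \cite{Bon}: there is an absolute constant $C$ such that for every $\psi\in L^\infty$ some $z\in\D$ satisfies
$$\dist(\psi,\Hi)\leq C\inf_{h\in\Hi}\|\psi-h\|_{L^2(\mu_z)}.$$
Let $(Z_\alpha)$ satisfy \eqref{net} and let $z_\alpha$ be the point corresponding to $\psi=f\overline{B_{Z_\alpha}}.$ Then
$$\|f\|_{Z_\alpha}\leq C\big(\|f-g\|_{L^2(\mu_{z_\alpha})}+\|g\|_{Z_\alpha}\big),\qquad g\in\cI.$$
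A subnet of $(z_\alpha)$ converges to some $m\in\cM.$ Along it $\mu_{z_\alpha}\to\mu_m$ weak-star, because representing measures are unique. Hence $\dist(f,\cI)\leq C\|f-g\|_{L^2(\mu_m)}$ for every $g\in\cI.$ \qed

\subsection*{\it Proof of Corollary \ref{cor3}}
If $\cF$ is a filter, then the closure of $\bigcup_{U\in\cF}U\Hi$ is stable under addition by $(a),$ so it is an ideal. By $(b)$ its inner functions are exactly the members of $\cF.$ Conversely, let $\cI$ be a closed ideal containing an inner function $U_0,$ and let $\cF$ be the family of all inner functions in $\cI.$ It satisfies $(b).$ Given $f_1,f_2$ in the unit ball of $\cI,$ we apply Theorem \ref{main3} to $U_0,f_1,f_2.$ The outer factor of $q$ is invertible, so its inner factor $U$ belongs to $\cF,$ and $\dist(f_j,U\Hi)\leq\delta.$ This proves both $(a)$ and the density of $\bigcup_{U\in\cF}U\Hi$ in $\cI.$ \qed

\section{\bf Approximation Lemmas.\label{sect3}}

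In this section and the next one, $C$ and $c$ denote positive absolute constants. For a vector or a matrix, $|\cdot|$ is the Euclidean (Hilbert--Schmidt) norm and $\|\cdot\|$ is its supremum over $\D.$ We write
$$\rho(z,w):=\Big|\frac{z-w}{1-\overline wz}\Big|,\qquad D(z,r):=\{w\in\D\ :\ \rho(z,w)<r\}.$$
We recall two results from \cite[Chapter VIII, Theorems 1.1 and 1.2]{Gar}. Let $G$ be smooth in a neighborhood of $\overline\D.$ The equation $\db w=G$ has a solution $w\in C(\overline\D)\cap C^\infty(\D)$ with $|w|\leq C\Lambda$ on $\T$ in each of the following cases:
\begin{itemize}
\item[(C)] the measure $|G|\,dxdy$ has Carleson norm at most $\Lambda$;
\item[(W)] the measures $|G|^2\log\frac1{|z|}\,dxdy$ and $|\partial G|\log\frac1{|z|}\,dxdy$ have Carleson norms at most $\Lambda^2$ and $\Lambda$ respectively.
\end{itemize}
The first is due to Carleson and H\"ormander and the second to Wolff. We need (W) with a bound inside the disk.

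\begin{lem}\label{wolff}
Let $G,\varphi\in C^\infty(\D)$ and $\Lambda>0$ satisfy $0\leq\varphi\leq1,$ $|G|^2\leq\Lambda^2\Delta\varphi$ and $|\partial G|\leq\Lambda\Delta\varphi.$ Then there is $w\in C^\infty(\D)$ such that $\db w=G$ and $|w|\leq C\Lambda$ in $\D.$
\end{lem}

\begin{proof}
Suppose first that $G$ and $\varphi$ are smooth near $\overline\D.$ For a polynomial $h$ we have $\Delta(e^\varphi|h|^2)\geq|h|^2\Delta\varphi,$ so Green's formula gives
$$\int_\D|h|^2\Delta\varphi\,\log\frac1{|z|}\,dxdy\leq e\int_\T|h|^2|d\xi|.$$
Thus $\Delta\varphi\log\frac1{|z|}\,dxdy$ has Carleson norm at most $C,$ and (W) provides a solution with $|w|\leq C\Lambda$ on $\T.$ Since $|\Delta w|=4|\partial G|,$ the function $\operatorname{Re}(\lambda w)+4\Lambda\varphi$ is subharmonic for every $\lambda\in\T.$ Hence $|w|\leq(C+4)\Lambda$ in $\D.$

In general we apply this to $sG(sz)$ and $\varphi(sz),$ $0<s<1,$ and obtain solutions of $\db w=G$ in the disks $s\D,$ all bounded by $C\Lambda.$ Their differences are analytic, so Montel's theorem gives a solution in $\D$ as $s\to1.$
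\end{proof}

The idea of the next lemma, cutting a function off where it is small, comes from Bourgain \cite{Bour}, who used a Carleson contour. We can afford a logarithmic loss, and then no contour is needed.

\begin{lem}\label{cut}
Let $W\subseteq\D$ be open and $0<\kappa\leq1/2.$ Let $u$ be analytic in $W,$ with $|u|\leq1$ and $\limsup_{z\to\zeta}|u(z)|\leq\kappa$ for every $\zeta\in\D\cap\partial W.$ Extend $u$ by $0$ to $\D\setminus W.$ Then there is $\widehat u\in\Hi$ such that
$$|\widehat u-u|\leq C\kappa\log(1/\kappa)\qquad\text{in }\D.$$
\end{lem}

\begin{proof}
Fix a smooth $\Psi:\C\to\C$ with $\Psi(\lambda)=0$ for $|\lambda|\leq2$ and $\Psi(\lambda)=\lambda$ for $|\lambda|\geq3.$ Fix also a smooth convex $\beta:\R\to\R$ which vanishes on $(-\infty,1/2],$ with $\beta'\leq1,$ and with $\beta''>0$ on $[\log2,\log3].$ Put $\ell:=\log(1/\kappa)$ and
$$u_0:=\kappa\Psi(u/\kappa),\qquad\varphi:=\ell^{-1}\beta\big(\log|u/\kappa|\big).$$
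Both functions vanish where $|u|<3\kappa/2,$ so they are smooth in $\D.$ Moreover $|u_0-u|\leq C\kappa,$ $0\leq\varphi\leq1$ and $\Delta\varphi\geq0.$ The function $G:=\db u_0$ is supported in $\{2\kappa\leq|u|\leq3\kappa\},$ and on this set
$$|G|\leq C|u'|,\qquad|\partial G|\leq C\frac{|u'|^2}{\kappa},\qquad\Delta\varphi\geq c\frac{|u'|^2}{\kappa^2\ell}.$$
Lemma \ref{wolff} applies with $\Lambda=C\kappa\ell,$ and we take $\widehat u:=u_0-w.$
\end{proof}

The first half of the following proof is Wolff's proof of the corona theorem, with a cutoff.

\begin{lem}\label{rank}
Let $\tau>0$ be smaller than a suitable absolute constant. Let $A$ be a $2\times2$ matrix over $\Hi$ with $\|A\|\leq1$ and $\|\det A\|\leq\tau^9.$ Then there is an analytic matrix $\widetilde A$ on $\{z\in\D:|A(z)|>\tau\}$ such that $\det\widetilde A=0$ and $|\widetilde A-A|\leq\tau/2.$
\end{lem}

\begin{proof}
Let $a=(a_1,\dots,a_4)$ be the list of the entries of $A.$ Fix a smooth function $\chi$ equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty),$ and put
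$$\psi_j:=\chi(|a|/\tau)\frac{\overline{a_j}}{|a|^2},\qquad G_{jk}:=\psi_j\db\psi_k.$$
We have $\psi_j=\tau^{-1}\Gamma_j(a/\tau),$ where $\Gamma_j$ is a fixed smooth function on $\C^4$ which is bounded together with its derivatives. Since $a$ is analytic,
$$|G_{jk}|\leq C\tau^{-3}|a'|,\qquad|\partial G_{jk}|\leq C\tau^{-4}|a'|^2.$$
Lemma \ref{wolff} with $\varphi=|a|^2$ gives $w_{jk}$ with $\db w_{jk}=G_{jk}$ and $|w_{jk}|\leq C\tau^{-4}.$ On $\{|a|>\tau\}$ we have $\sum a_k\psi_k=1$ and $\sum a_k\db\psi_k=0.$ Therefore the functions
$$x_j:=\psi_j+\sum_k(w_{jk}-w_{kj})a_k$$
are analytic there, are bounded by $C\tau^{-4},$ and satisfy $\sum a_jx_j=1.$ We arrange them, with suitable signs, in a $2\times2$ matrix $X$ such that
$$\det(A-tX)=\det A-t+t^2\det X,\qquad t\in\C.$$
As $|\det A\det X|\leq C\tau<1/4,$ this polynomial has the analytic root
$$t:=\frac{2\det A}{1+\sqrt{1-4\det A\det X}},\qquad |t|\leq2\tau^9.$$
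We take $\widetilde A:=A-tX$ and note that $|tX|\leq C\tau^5\leq\tau/2.$
\end{proof}

\section{\bf Proof of Theorem \ref{main3}.\label{sect4}}

The theorem will be deduced in subsection \ref{sect43} from the following proposition.

\begin{prop}\label{stab}
There are absolute constants $C,\gamma>0$ with the following property. If $A$ is a $2\times2$ matrix over $\Hi$ with $\|A\|\leq1$ and $\|\det A\|\leq\eps,$ where $\eps>0,$ then there are a column $u$ and a row $v$ over $\Hi$ such that
$$\|u\|\leq C,\qquad\|v\|\leq C,\qquad\|A-uv\|\leq C\eps^\gamma.$$
\end{prop}

The plan is to factor the matrix $\widetilde A$ of Lemma \ref{rank} in such a way that {\it both} factors are small where $A$ is small, and then to apply Lemma \ref{cut} to each of them. Balancing the two factors requires a correction of periods, a difficulty which also appears in Treil's work on the stable rank \cite{Tre}. The correction is cheap around a component of a sublevel set of $|A|$ which carries a large Riesz mass. The other components contain at most one very small disk on which $\widetilde A$ may be undefined, and these disks can be filled in.

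\subsection{The sublevel sets\label{sect41}}

We may assume that $A\not\equiv0$ and that $\eps$ is smaller than any given absolute constant. We define $\sigma,\tau,r,\ell$ by
$$\eps=\sigma^{360},\qquad\tau:=\sigma^{40},\qquad r:=\sigma^{10},\qquad\ell:=\log(1/\sigma).$$
Let $\widetilde A$ be given by Lemma \ref{rank}. By Montel's theorem it suffices to treat the dilations $A(sz),$ $0<s<1.$ Dilating $\widetilde A$ too, we may assume that $A$ is analytic in a disk $\D'\supset\overline\D$ and that $\widetilde A$ is defined on $\{z\in\D':|A(z)|>\tau\}.$ By Schwarz's lemma,
\begin{equation}\label{schwarz}
|A(z)-A(w)|\leq2\rho(z,w),\qquad z,w\in\D.
\end{equation}
Let $\nu:=\frac1{2\pi}\Delta\log|A|$ be the Riesz measure of the subharmonic function $\log|A|.$ For an open set $\Omega\subseteq\D$ we put
$$p_\Omega(z):=\int_\Omega\log\frac1{\rho(z,w)}\,d\nu(w).$$
Since $|A|\leq1,$ the Riesz decomposition gives
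\begin{equation}\label{riesz}
p_\D\leq\log(1/|A|).
\end{equation}

By Sard's theorem there is $\eta\in[\sigma,2\sigma]$ such that $\eta^2$ is a regular value of $|A|^2$ and of its restriction to $\T.$ Then $\{z\in\D:|A(z)|<\eta\}$ has finitely many components, and their closures are disjoint. If the closure of a component $\Omega$ lies in $\D,$ then $\Omega$ is a smooth Jordan domain, by the maximum principle. We call such a component {\it light} if $\nu(\Omega)<3/2$ and {\it heavy} otherwise. The remaining components, whose closures meet $\T,$ are called {\it boundary} components.

Let $\Omega_1,\dots,\Omega_J$ be the light components which meet $\{|A|\leq\tau\}.$ We choose $z_j\in\Omega_j$ with $|A(z_j)|\leq\tau,$ we put $D_j:=D(z_j,r),$ and we let $b$ be the Blaschke product with zeros $z_1,\dots,z_J.$

\begin{lem}\label{light}
The following assertions hold.
\begin{itemize}
\item[$i.$] $D(z_j,\sigma/3)\subseteq\Omega_j,$ and $|A|>\tau$ on $\Omega_j\setminus D_j.$
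\item[$ii.$] $|b|\geq\sigma^{14}$ on each circle $\partial D_j.$
\item[$iii.$] $\sum_j\big(1-\rho(z,z_j)^2\big)\leq C\ell$ for every $z\in\D.$
\end{itemize}
\end{lem}

\begin{proof}
The function $\log|A|+p_{\Omega_j}$ extends harmonically to $\Omega_j$ and is at least $\log\eta$ at its boundary. So $p_{\Omega_j}\geq\log(\sigma/|A|)$ in $\Omega_j.$ Let $\zeta\in\Omega_j$ satisfy $|A(\zeta)|\leq\tau.$ By \eqref{schwarz} we have $D(\zeta,\sigma/3)\subseteq\Omega_j,$ and $|A|\leq3\tau$ on $\partial D(\zeta,\tau).$ Averaging $p_{\Omega_j}$ over this circle with respect to harmonic measure at $\zeta,$ we get
\begin{equation}\label{mean}
\int_{\Omega_j}\log\frac1{\max\{\tau,\rho(\zeta,w)\}}\,d\nu(w)\geq39\ell-\log3.
\end{equation}
Suppose that $\rho(\zeta,z_j)\geq r.$ Every $w$ is at distance at least $r/2$ from one of these two points. Adding the inequalities \eqref{mean} for $\zeta$ and for $z_j,$ we obtain
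$$\tfrac32\,(40\ell+10\ell+\log2)\geq78\ell-2\log3,$$
which is false for large $\ell.$ This proves $i.$

For $\zeta=z_j,$ the inequality \eqref{mean} also gives $40\ell\,\nu(D_j)+15\ell\geq39\ell-\log3,$ whence $\nu(D_j)\geq1/2.$ If $z\in\D\setminus\Omega_j,$ then $w\mapsto\log(1/\rho(z,w))$ is positive and harmonic in $D(z_j,\sigma/3).$ By Harnack's inequality its values on $D_j$ are at least half of its value at $z_j.$ Thus $\log(1/\rho(z,z_j))\leq4p_{\Omega_j}(z).$ Summing over $j$ and using \eqref{riesz}, we find that $|b|\geq\sigma^4$ wherever $|A|\geq\eta.$ Also $|b|=1$ on $\T.$ We now apply the minimum principle in each component of $\{|A|<\eta\},$ after removing from $b$ the zero which may lie in it. This gives
$$|b(z)|\geq\sigma^4\quad\text{for }z\notin\bigcup_j\Omega_j,\qquad\quad|b(z)|\geq\sigma^4\rho(z,z_j)\quad\text{for }z\in\Omega_j.$$
Assertion $ii$ follows. So does $iii,$ with the bound $1+8\ell,$ because $1-x^2\leq2\log(1/x).$
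\end{proof}

\subsection{Proof of Proposition \ref{stab}\label{sect42}}

Let $V$ be the open set obtained by removing from $\D$ the closures of all the heavy and boundary components, and let
$$W:=V\setminus\bigcup_j\overline{D_j}.$$
We have $|A|\leq\eta$ on $\D\setminus V,$ so we may assume that $V\neq\emptyset.$ Note that $\overline{\Omega_j}\subset V,$ that $|A|=\eta$ on $\D\cap\partial V,$ and that $|A|>\tau$ on $\overline W$ by Lemma \ref{light}. The bounded components of $\C\setminus W$ are the disks $\overline{D_j}$ and the closures of the heavy components. We call them the {\it holes}.

\medskip
\textit{Step 1. A balanced factorization on $W.$}
On $\{|A|>\tau\}$ the matrix $\widetilde A$ has rank exactly one. On each component of this set we take a column of $\widetilde A$ which is not identically zero, and we divide out the common zeros of its entries by Weierstrass' theorem. We obtain $\widetilde A=u_0v_0,$ where the column $u_0$ and the row $v_0$ are analytic and never vanish.

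Let $H_0$ be the solution of the Dirichlet problem in $W$ with boundary values $\frac12\log(|v_0|/|u_0|).$ Let $k_j$ be the Green function of $V$ with pole $z_j,$ taken to be $0$ on the components of $V$ which do not contain $z_j.$ Then $0\leq k_j\leq\log(1/\rho(\cdot,z_j)),$ and $k_j=0$ on $\partial V.$ We consider
$$H:=H_0+\sum_j\theta_jk_j+\sum_{\Omega\text{ heavy}}\theta_\Omega\frac{p_\Omega}{\nu(\Omega)},\qquad\theta_j,\theta_\Omega\in[-\tfrac12,\tfrac12].$$
This function is harmonic in $W.$ It is continuous on $\overline W,$ because no component of $\C\setminus W$ or $\C\setminus V$ is a point and $\nu$ has a smooth density near each $\partial\Omega.$

The conjugate of $k_j$ has period $-2\pi$ around $\overline{D_j}$ and period $0$ around the other disks $\overline{D_i}.$ The conjugate of $p_\Omega/\nu(\Omega)$ has period $-2\pi$ around $\overline\Omega$ and period $0$ around all the other holes. We can therefore choose first the $\theta_j,$ and then the $\theta_\Omega,$ so that the period of the conjugate of $H$ around each hole belongs to $2\pi\mathbb Z.$ Every cycle in $W$ is homologous to an integer combination of curves around the holes. Hence $e^H=|h|$ for some analytic function $h$ in $W.$ We put
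$$u_1:=hu_0,\qquad v_1:=v_0/h,\qquad\text{so that}\quad u_1v_1=\widetilde A\quad\text{in }W.$$
The functions $|u_1|$ and $|v_1|$ extend continuously to $\overline W,$ and on $\partial W$ they are equal to $|\widetilde A|^{1/2}e^{\pm(H-H_0)}.$ Since $\nu(\Omega)\geq3/2$ for heavy components, \eqref{riesz} gives
$$|H-H_0|\leq\frac12\sum_jk_j+\frac13\log\frac1{|A|}.$$
Using also $|\widetilde A|\leq2|A|$ and Lemma \ref{light}, we obtain
\begin{equation}\label{bal}
|u_1|,|v_1|\leq2|A|^{1/6}\quad\text{on }\partial V,\qquad\quad|u_1|,|v_1|\leq2|b|^{-1/2}\leq2\sigma^{-7}\quad\text{on }\partial D_j.
\end{equation}
By the maximum principle, $|u_1|,|v_1|\leq2\sigma^{-7}$ throughout $W.$

\medskip
\textit{Step 2. Filling in the disks $D_j.$}
Let $\chi$ be a smooth function equal to $0$ on the disks $D(z_j,2r)$ and to $1$ outside the disks $D(z_j,3r),$ with $|\nabla\chi|\leq C/(r(1-|z_j|))$ on $D(z_j,3r).$ The column $G:=u_1\db\chi,$ extended by $0,$ is smooth and has compact support in $\D.$ Moreover
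$$\int_{D(z_j,3r)}|G|\,dxdy\leq Cr\sigma^{-7}(1-|z_j|)=C\sigma^3(1-|z_j|).$$
By assertion $iii$ of Lemma \ref{light}, writing $\zeta=x+iy,$
\begin{equation}\label{carl}
\int_\D\frac{1-|z|^2}{|1-\overline z\zeta|^2}\,|G(\zeta)|\,dxdy\leq C\sigma^3\ell,\qquad z\in\D.
\end{equation}
So $|G|\,dxdy$ has Carleson norm at most $C\sigma^3\ell.$ By (C), applied to each entry, there is a solution of $\db w=G$ with $|w|\leq C\sigma^3\ell$ on $\T.$ The Cauchy--Pompeiu formula for $\zeta\mapsto w(\zeta)(1-|z|^2)/(1-\overline z\zeta)$ reads
$$w(z)=P[w](z)-\frac1\pi\int_\D\frac{(1-|z|^2)\,G(\zeta)}{(\zeta-z)(1-\overline z\zeta)}\,dxdy,$$
where $P[w]$ is the Poisson integral of $w_{|\T}.$ If $z\notin\bigcup\Omega_j,$ then $\rho(z,\zeta)\geq\sigma/4$ on the support of $G.$ Thus \eqref{carl} yields
\begin{equation}\label{small}
|w(z)|\leq C\sigma^2\ell\leq\sigma,\qquad z\in\D\setminus\bigcup_j\Omega_j.
\end{equation}
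The column $u_2:=\chi u_1-w,$ where $\chi u_1:=0$ on $\overline{D_j},$ is analytic in $V.$ By \eqref{bal} and \eqref{small}, the upper limit of $|u_2|$ at a point of $\partial V$ is at most $2|A|^{1/6}+\sigma.$ Hence $|u_2|\leq3$ in $V,$ and this upper limit is at most $3\sigma^{1/6}$ on $\D\cap\partial V.$ In the same way we construct a row $v_2$ from $v_1.$ By \eqref{small} and Lemma \ref{rank},
\begin{equation}\label{prod}
|u_2v_2-A|\leq C\sigma\qquad\text{on }V\setminus\bigcup_j\Omega_j.
\end{equation}

\medskip
\textit{Step 3. Extension to $\D.$}
We extend $u_2$ and $v_2$ by $0$ to $\D\setminus V,$ where \eqref{prod} remains true since $|A|\leq2\sigma.$ We apply Lemma \ref{cut}, with $\kappa=\sigma^{1/6},$ to the entries of $u_2/3$ and $v_2/3.$ This gives a column $u$ and a row $v$ over $\Hi$ such that
$$|u-u_2|+|v-v_2|\leq C\sigma^{1/6}\ell\leq C\sigma^{1/7}\qquad\text{in }\D.$$
Therefore $\|u\|,\|v\|\leq C,$ and $|uv-A|\leq C\sigma^{1/7}$ outside $\bigcup\Omega_j.$ This union is relatively compact in $\D,$ so the last estimate holds in all of $\D$ by the maximum principle. The proposition is proved, with $\gamma=1/2520.$ \qed

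\subsection{Proof of Theorem \ref{main3}\label{sect43}}

The case $n=1$ is trivial. Let $n=2,$ let $F$ be the row $\frac12(f_1,f_2),$ and let $0<\eps\leq1/2.$ A bounded measurable matrix function on $\T$ which is uniformly positive definite can be written as $A^*A,$ where $A$ and $A^{-1}$ have entries in $\Hi$ \cite{WM}. We choose such a matrix with
$$A^*A=F^*F+\eps^2\,\mathrm{Id}\qquad\text{a.e. on }\T.$$
On $\T$ we have
$$|A|^2=|F|^2+2\eps^2\leq1,\qquad|\det A|=\eps\sqrt{|F|^2+\eps^2}\leq\eps,\qquad|FA^{-1}|\leq1,\qquad|A^{-1}|\leq2/\eps.$$
Let $u$ and $v=(v_1^0,v_2^0)$ be given by Proposition \ref{stab}, and put $q_0:=2FA^{-1}u.$ This is a combination of $f_1$ and $f_2$ with coefficients in $\Hi$ of norm at most $C/\eps.$ We have $\|q_0\|\leq C_0$ for an absolute constant $C_0,$ and
$$|(f_1,f_2)-q_0v|=2\,|FA^{-1}(A-uv)|\leq C\eps^\gamma\leq\delta/2,$$
provided that $\eps=c\,\delta^{1/\gamma}.$

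To normalize, let $O$ be the outer function with $|O|=\max\{|v_1^0|,|v_2^0|,1/C_0\}$ on $\T.$ Then $\|O\|\leq C$ and $\|q_0O\|\leq1+\delta/2.$ The functions
$$q:=\frac{q_0O}{1+\delta/2},\qquad v_j:=\frac{v_j^0}{O}$$
have norm at most $1,$ and $\|qv_j-q_0v_j^0\|\leq\delta/2.$ This proves the case $n=2,$ with $K=C\delta^{-1/\gamma}.$

For $n>2$ we apply the induction hypothesis to $f_1,\dots,f_{n-1}$ with precision $\delta/2,$ obtaining a function $q'.$ We then apply the case $n=2$ to $q',f_n$ with precision $\delta/2.$ The errors add and the bounds on the coefficients multiply, which completes the proof. \qed

\section{\bf Proof of Theorem \ref{main2}.\label{sect5}}

We first recall some facts from Hoffman's theory, see \cite{Hof} and \cite[Chapter X]{Gar}. The map $L_z(\lambda):=(\lambda+z)/(1+\overline z\lambda)$ extends to a continuous map $(m,\lambda)\mapsto L_m(\lambda)$ from $\cM\times\D$ to $\cM.$ The set $L_m(\D)$ is the Gleason part of $m,$ and $f\circ L_m\in\Hi$ for $f\in\Hi.$ If $m'=L_m(\lambda),$ then $L_{m'}$ is the composition of $L_m$ with an automorphism of $\D$ sending $0$ to $\lambda.$ By definition, $\ord(f,m)$ is the order of the zero of $f\circ L_m$ at the origin. The set $\cG$ is open, and it is the union of the closures of the interpolating sequences. We will use two consequences of \cite[Chapter X, Lemma 1.4 and Corollary 1.6]{Gar}, and a theorem of Su\'arez \cite{Sua}.
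\begin{itemize}
\item[(H1)] If $\Sigma\subset\cG$ is compact, there is a finite union $S$ of interpolating sequences such that $\Sigma\cap\D\subseteq\bigcup_{w\in S}D(w,1/4).$
\item[(H2)] For every $0<\eps<1$ there is $s<1$ with the following property. If $\mathcal O$ is a neighborhood of $m\in\cG,$ then $m$ lies in the closure of an interpolating sequence $S\subset\mathcal O\cap\D$ such that $\prod_{w\in S\setminus\{z\}}\rho(z,w)\geq1-\eps$ whenever $z\in S$ or $\rho(z,S)\geq s.$
\item[(S)] The compact set $\cM\setminus\cG$ is totally disconnected.
\end{itemize}

From now on $\cI$ is a closed ideal, $(Z_\alpha)$ is a net given by Theorem \ref{main1}, and $B_\alpha:=B_{Z_\alpha}.$ We put
$$f^*(m):=\max_{|\lambda|\leq1/2}|f(L_m(\lambda))|,\qquad\Theta^*_\cI(m):=\sup\{g^*(m)\ :\ g\in\cI,\ \|g\|\leq1\}.$$
The function $f^*$ is continuous on $\cM,$ so $\Theta^*_\cI$ is lower semicontinuous. If $\|g\|\leq1,$ we can write $g=B_\alpha k+e$ with $\|e\|=\|g\|_{Z_\alpha}$ and $\|k\|\leq1+\|e\|.$ Hence $|g|\leq|B_\alpha|+2\|g\|_{Z_\alpha}$ on $\cM.$ A finite covering argument now shows that, for a continuous real function $h$ on a compact set $\Sigma\subseteq\cM,$
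\begin{equation}\label{dini}
\begin{aligned}
h<\Theta_\cI\ \text{ on }\Sigma\quad&\Longrightarrow\quad h<|B_\alpha|\ \text{ on }\Sigma\ \text{ for large }\alpha,\\
h<\Theta^*_\cI\ \text{ on }\Sigma\quad&\Longrightarrow\quad h<B_\alpha^*\ \text{ on }\Sigma\ \text{ for large }\alpha.
\end{aligned}
\end{equation}
In particular every neighborhood of $E_\cI$ contains $Z_\alpha$ for large $\alpha.$

\subsection{Technical Lemmas}

\begin{lem}\label{divide}
Let $B$ be a finite Blaschke product, $\|f\|\leq1,$ $0<\kappa\leq1/2,$ and let $\cN\subseteq\cM$ be open. Suppose that $f/B$ has no pole in $\D\setminus\cN$ and that $|f/B|\leq\kappa$ on $\D\cap\partial\cN.$ Then
$$\dist(f,B\Hi)\leq C\kappa\log(1/\kappa)+\sup_\cN|f|,$$
where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Let $W:=\D\setminus\overline\cN,$ so that $\D\cap\partial W\subseteq\partial\cN.$ Since $|B(z)|\to1$ as $|z|\to1,$ the maximum principle gives $|f/B|\leq1$ in $W.$ We apply Lemma \ref{cut} to $u=f/B$ on $W,$ and we approximate $f$ by $B\widehat u.$
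\end{proof}

In the next two lemmas we assume that $E_\cI$ contains no nontrivial Gleason part. This means that $\Theta^*_\cI>0$ on $\cG.$

\begin{lem}\label{unif}
There is $c_0>0$ such that $\Theta_\cI^*>c_0$ on $\cG.$
\end{lem}

\begin{proof}
Suppose not. Let $s_1\leq s_2\leq\cdots$ correspond in (H2) to $\eps=2^{-k},$ $k\geq1.$ We construct points $m_k\in\cG$ and interpolating sequences $S_k$ by induction. The set $T:=S_1\cup\dots\cup S_{k-1}$ has compact closure in $\cG.$ So there are $g_1,\dots,g_n$ in the unit ball of $\cI$ such that $\max_ig_i^*$ is bounded away from $0$ on $T.$ By Montel's theorem and conformal invariance, there is $t>0$ such that $\max_ig_i^*(z)\geq t$ for every $z\in\D$ with $\rho(z,T)<s_k.$ We choose $m_k\in\cG$ with $\Theta^*_\cI(m_k)<\min\{t,1/k\}.$ We then obtain $S_k$ from (H2), applied to $m_k$ with $\eps=2^{-k}$ and $\mathcal O=\{\max_ig_i^*<t\}.$

By construction $\rho(S_k,S_l)\geq\max\{s_k,s_l\}$ for $k\neq l.$ Hence $S:=\bigcup S_k$ satisfies
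$$\prod_{w\in S\setminus\{z\}}\rho(z,w)\geq\prod_{k\geq1}(1-2^{-k})>0,\qquad z\in S,$$
so it is interpolating. Its closure is a compact subset of $\cG$ which contains every $m_k.$ On this set the positive lower semicontinuous function $\Theta_\cI^*$ is bounded away from $0,$ a contradiction.
\end{proof}

\begin{lem}\label{local}
Let $f\in\Hi$ satisfy $\ord(f,\cdot)\geq\ord(\cI,\cdot)$ on $\cM,$ and let $\Sigma\subset\cG$ be compact. Then $\lim_\alpha\|f\|_{Z_\alpha\cap\Sigma}=0.$
\end{lem}

\begin{proof}
Fix $\eps>0$ and $m\in\Sigma.$ The function $f\circ L_m$ vanishes at the common zeros of the functions $g\circ L_m,$ $g\in\cI,$ with at least the same multiplicities. So it belongs to the ideal that they generate in the principal ideal domain of functions analytic near $\{|\lambda|\leq1/2\}.$ Thus there are finitely many $g_i\in\cI$ and polynomials $P_i$ such that
$$\Big|f\circ L_m-\sum_iP_i\cdot(g_i\circ L_m)\Big|<\eps\qquad\text{on }\{|\lambda|\leq1/2\}.$$
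This inequality persists in a neighborhood of $m,$ and finitely many such neighborhoods cover $\Sigma.$ Since $\|g_i\|_{Z_\alpha}\to0,$ we conclude that for large $\alpha$ and every $z\in\Sigma\cap\D$ there is an analytic function $e_z$ on $D(z,1/2)$ with
\begin{equation}\label{ez}
|e_z|\leq2\eps,\qquad e_z=f\quad\text{on }Z_\alpha\cap D(z,1/2).
\end{equation}

By \eqref{dini} and Lemma \ref{unif}, we have $B_\alpha^*>c_0$ on $\Sigma$ for large $\alpha.$ The $\rho$-diameter of $D(z,1/2)$ is $4/5.$ Hence, for $z\in\Sigma\cap\D,$ this disk contains at most $N$ points of $Z_\alpha,$ where $N\geq1$ depends only on $c_0.$ Put $Y:=Z_\alpha\cap\Sigma.$ It follows from (H1) that
\begin{equation}\label{cn}
\sup_{z\in\D}\ \sum_{\zeta\in Y}\big(1-\rho(z,\zeta)^2\big)\leq C_1,
\end{equation}
where $C_1,$ like $C_2$ below, does not depend on $\alpha$ or $\eps.$

Let $R$ be the union of the closures of the disks $D(\zeta,1/(8N)),$ $\zeta\in Y.$ A connected union of $N+1$ of these disks would have all its centers in some $D(\zeta,1/2),$ $\zeta\in Y,$ which is impossible. So each component of $R$ consists of at most $N$ disks and lies in some $D(\zeta,1/2),$ $\zeta\in Y.$ We define $e:=e_\zeta$ near that component. By \eqref{cn}, the function $1/B_Y$ is bounded on $\partial R$ and arc length on $\partial R$ is a Carleson measure, with bounds depending only on $C_1$ and $N.$ By duality, \eqref{ez} and the residue theorem,
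$$\|f\|_Y=\sup_h\Big|\frac1{2\pi}\int_\T\frac{fh}{B_Y}\,dz\Big|=\sup_h\Big|\frac1{2\pi}\int_{\partial R}\frac{eh}{B_Y}\,dz\Big|\leq C_2\,\eps,$$
where $h$ runs over the unit ball of the Hardy space $\mathcal H^1.$
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

We may assume that $\|f\|\leq1/2.$ Let $\eps>0$ be small.

\medskip
\textit{Assertion $i.$} We choose an open set $\cN\supseteq E_\cI$ such that $|f|\leq\eps\Theta_\cI$ on $\overline\cN.$ On $\partial\cN$ we have $\Theta_\cI>0,$ and so $|f|/(2\eps)<\Theta_\cI.$ By \eqref{dini}, for large $\alpha$ we have $Z_\alpha\subset\cN$ and $|f|<2\eps|B_\alpha|$ on $\partial\cN.$ Lemma \ref{divide} and Theorem \ref{main1} give
$$\dist(f,\cI)=\lim_\alpha\|f\|_{Z_\alpha}\leq C\eps\log(1/\eps).$$
Hence $f\in\cI.$

\medskip
\textit{Assertion $ii.$} Suppose that $\ord(f,\cdot)\geq\ord(\cI,\cdot).$ Then $f^*=0$ on the compact set $E_\cI\setminus\cG.$ By (S) there is a set $Q,$ both open and closed in $\cM\setminus\cG,$ such that $E_\cI\setminus\cG\subseteq Q\subseteq\{f^*<\eps\}.$ We choose an open set $\cN\supseteq Q$ whose closure lies in $\{f^*<\eps\}$ and contains no other point of $\cM\setminus\cG.$ Then $\partial\cN\subset\cG,$ and
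$$(E_\cI\setminus\cN)\cup\{L_m(\lambda)\ :\ m\in\partial\cN,\ |\lambda|\leq1/2\}$$
is a compact subset of $\cG.$ Let $\Sigma\subset\cG$ be a compact neighborhood of it.

For large $\alpha$ we have $Z_\alpha\subset\cN\cup\Sigma$ and $B_\alpha^*>c_0$ on $\Sigma.$ Moreover, by Lemma \ref{local}, there is $f_\alpha\in\Hi$ which vanishes on $Z_\alpha\cap\Sigma$ and satisfies $\|f-f_\alpha\|\leq\eps.$ Thus $f_\alpha/B_\alpha$ has no pole in $\D\setminus\cN$ and none in $\Sigma.$

Let $z\in\D\cap\partial\cN.$ The closure of $D(z,1/2)$ lies in $\Sigma,$ and $|f_\alpha|\leq2\eps$ on it. The family $\{h\in\Hi:\|h\|\leq1,\ h^*(0)\geq c_0\}$ is compact for locally uniform convergence and does not contain $0.$ So there is $c_1>0,$ depending only on $c_0,$ such that each of its members has modulus at least $c_1$ on some circle $\{|\lambda|=t\},$ $1/4\leq t\leq1/2.$ Applying this to $B_\alpha\circ L_z$ and using the maximum principle, we get $|(f_\alpha/B_\alpha)(z)|\leq2\eps/c_1.$ Lemma \ref{divide} and Theorem \ref{main1} now give
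$$\dist(f,\cI)\leq3\eps+C\,\frac{2\eps}{c_1}\log\frac{c_1}{2\eps}.$$
Since $c_1$ does not depend on $\eps,$ we conclude that $f\in\cI.$ The opposite inclusion is obvious. \qed

\end{document}
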